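# Bounded and completely bounded Hochschild cohomology of von Neumann algebras coincide

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every von Neumann algebra $M\subset B(H)$ and every weak\*-closed $M$-bimodule $X\subset B(H)$, we prove that the natural map $H^n_{cb}(M,X)\to H^n(M,X)$ is an isomorphism. Consequently $H^n(A,B(H))=0$ for every represented C\*-algebra $A$ and every $n\ge1$.

## 1. Introduction

The two classical vanishing problems for bounded Hochschild cohomology concern $H^n(M,M)$ and $H^n(M,B(H))$. Huang, Ma and Wei [HMW] studied the cohomology of algebras of creation operators on Fock space, partly in the hope of approaching such problems for free group factors. We use creation operators with coefficients in $M$ to treat all von Neumann algebras and all weak\*-closed operator bimodules.

The best previous results are the following.

- Johnson, Kadison and Ringrose [JKR] proved vanishing for hyperfinite $M$.
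- The completely bounded groups $H^n_{cb}(M,B(H))$ and $H^n_{cb}(M,M)$ always vanish. These are theorems of Christensen, Effros and Sinclair [CES] and of Christensen and Sinclair [SS, Chapter 4]. The bounded theory reduces to the completely bounded one for properly infinite and McDuff algebras [CES].
- Christensen, Pop, Sinclair and Smith [CPSS] proved $H^n(M,M)=H^n(M,B(H))=0$ for factors with property $\Gamma$.
- Two 2026 preprints of OpenAI prove $H^n(M,M)=0$ for all $M$ (the Kadison–Ringrose conjecture) [O1], and $H^1(A,B(H))=0$ for all $A$ [O2]. By [Ki], the latter is Kadison's similarity conjecture.

To my knowledge, the problem for $H^n(M,B(H))$ remained open in every degree $n\ge2$, already for free group factors.

**Theorem A.** *Let $M\subset B(H)$ be a von Neumann algebra and $X\subset B(H)$ a weak\*-closed $M$-bimodule. The natural map $H^n_{cb}(M,X)\to H^n(M,X)$ is bijective for every $n\ge1$.*

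**Theorem B.** *Let $A$ be a C\*-algebra with a nondegenerate \*-representation on $H$. Then*
$$H^n(A,B(H))=0\qquad(n\ge1).$$
*Every bounded $n$-cocycle $\phi$ has a primitive of norm at most $K_n\|\phi\|$, where $K_n$ depends only on $n$. The same holds with coefficients in any injective von Neumann algebra containing the image of $A$.*

Theorem A and the cases $n\ge2$ of Theorem B are new. The Kadison–Ringrose and similarity theorems follow from the cases $X=M$ and $n=1$, respectively. Neither is used in the proof.

**Method and credit.** We extend a cochain to a free product and expand it as a sum over pairings, where each pair carries a long random word. The key new fact (§6) is that boundedness alone kills every pairing whose complexity exceeds a bound depending only on $n$. A genus expansion therefore becomes a polynomial of bounded degree in the inverse matrix size. Interpolation recovers its planar part, and the planar part controls the completely bounded norm (§7).

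Popa's free independence, symmetrization and a Hankel matrix appear in degree one in [O2]. Random-walk averaging of cocycles appears in [O1]. Estimate (5.2) is an analogue of [CPSS, Theorem 3.3]. Interpolation in the inverse matrix size is in the spirit of [CGTV].

## 2. Homological reductions

Let $C^n$ be the space of bounded $n$-linear maps $M^n\to X$, with $C^0=X$. Multilinear maps are amplified by the rule for matrix multiplication:
$$\phi_N(a_1,\dots,a_n)_{ij}=\sum_k\phi\big((a_1)_{ik_1},\dots,(a_n)_{k_{n-1}j}\big).$$
We call $\phi$ completely bounded (cb) if $\|\phi\|_{cb}=\sup_N\|\phi_N\|<\infty$. For each directed set we fix a cofinal ultrafilter and use it to take weak\* limits of bounded nets. In an iterated limit, the rightmost limit is taken first.

On $C^n$ the coboundary is $\delta=\sum_{j=0}^{n+1}(-1)^jd^j$. Here $d^0$ and $d^{n+1}$ are the module actions, and the other $d^j$ multiply arguments $j$ and $j+1$. Put
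$$s^i\phi(a_1,\dots,a_{n-1})=\phi(a_1,\dots,a_i,1,a_{i+1},\dots,a_{n-1})\qquad(0\le i<n),$$
and $s^i=0$ for $i\ge n$. Two operators on the complex are *homotopic* if their difference is $\delta h+h\delta$, where $h$ is linear and preserves cb cochains.

**Lemma 1.** *Let $T_0,\dots,T_{n+1}$ be linear operators on each $C^n$ that preserve cb cochains and satisfy*
$$T_id^j=d^jT_{i-1}\quad(j<i),\qquad T_id^j=d^jT_i\quad(j\ge i).\tag{2.1}$$
*Then the operators given on $C^n$ by $T_0$ and by $T_{n+1}$ are homotopic.*

*Proof.* Use the prism operator $h=\sum_{i<n}(-1)^is^iT_{i+1}$. The product $s^id^j$ equals $d^js^{i-1}$ for $j<i$, the identity for $j=i,i+1$, and $d^{j-1}s^i$ for $j>i+1$. In $h\delta$, the identity terms telescope to $T_0-T_{n+1}$, and the others sum to $-\delta h$. ∎

For unitaries $g_i\in M_N(M)$ put
$$F_\phi(g_0,\dots,g_n)=g_0\,\phi_N(g_0^*g_1,\dots,g_{n-1}^*g_n)\,g_n^*.$$
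Extend $F_\phi$ multilinearly to formal combinations $\sum\lambda_g[g]$. In this notation $d^j$ deletes argument $j$, and $s^i$ repeats argument $i$.

Let $\mathcal N_i=(1-d^0s^0)\cdots(1-d^{i-1}s^{i-1})$, and let $\mathcal N=\mathcal N_n$ on $C^n$. This is the classical normalization operator, and
$$F_{\mathcal N\phi}(g_0,\dots,g_n)=F_\phi\big([g_0]-[g_1],\dots,[g_{n-1}]-[g_n],[g_n]\big).\tag{2.2}$$
It is homotopic to the identity. Indeed, $\mathcal N_id^j=0$ for $j<i$ whenever the target degree is at least $i$, and hence $\mathcal N_{i+1}=\mathcal N_i\big(1-(-1)^i(\delta s^i+s^i\delta)\big)$.

Sections 3–7 prove the following.

**Theorem C.** *If $M$ is of type $\mathrm{II}_1$, there is an operator $P$ homotopic to the identity such that*
$$\|\mathcal NP\phi\|_{cb}\le C_n\|\phi\|\qquad(\phi\in C^n,\ n\ge1),$$
*where $C_n$ depends only on $n$.*

*Deduction of Theorem A.* We use the standard reduction that both cohomologies can be computed with cochains that are multimodular over any given hyperfinite von Neumann subalgebra ([JKR], [CES], [SS, Chapter 3]). In particular, both split over the finite type I, properly infinite and type $\mathrm{II}_1$ summands $Me$, with coefficients $eXe$.

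The first summand is hyperfinite. A cochain multimodular over it equals $a_1\cdots a_n\phi(1,\dots,1)$, so it is cb.

The second summand contains $B(\ell^2)$ unitally. For a cochain multimodular over $B(\ell^2)$, we have $\phi_N(a_1,\dots,a_n)=v^*\phi(va_1v^*,\dots,va_nv^*)v$, where $v$ is a row of $N$ isometries in $B(\ell^2)$ with orthogonal ranges. Such a cochain is again cb.

On the third summand, Theorem C gives $1-\mathcal NP=\delta h+h\delta$. So every cocycle $\phi$ is cohomologous to the cb cocycle $\mathcal NP\phi$. If $\phi=\delta\chi$ is cb, then $\mathcal NP\chi+h\phi$ is a cb primitive. ∎

*Deduction of Theorem B.* For a faithful representation, $H^n(A,B(H))\cong H^n(A'',B(H))$ by [JKR]. This group vanishes by Theorem A and [CES]. In general, add a faithful representation and then compress to $H$.

If no constant $K_n$ existed, a direct sum of norm-one cocycles requiring larger and larger primitives would have no bounded primitive. For injective coefficients, compose a primitive with a conditional expectation. ∎

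## 3. Extension to Fock space

From now on $M$ is of type $\mathrm{II}_1$, with center-valued trace $E$. Fix a countably infinite alphabet with a fixed-point-free involution $\alpha\mapsto\bar\alpha$. Letters are *fresh* if their pairs $\{\alpha,\bar\alpha\}$ are distinct and not otherwise in use.

The Fock construction [Pi, Sh] gives a Hilbert space $\mathcal F\supset H$, a representation of $M$ on $\mathcal F$ extending the given one, and isometries $\ell_\alpha$. These generate $\mathcal F$ from $H$ and satisfy
$$\ell_\alpha^*a\ell_\beta=\delta_{\alpha\beta}E(a)\quad(a\in M),\qquad \ell_\alpha^*H=0.\tag{3.1}$$
By Pimsner's theorem, $C^*(M,\ell_\alpha)$ is universal for the first relation. Let $\mathcal P$ be the \*-algebra generated by $M$ and the operators $c_\alpha=\ell_\alpha+\ell_{\bar\alpha}^*$. Compression to $H$ defines a map $\Phi:\mathcal P\to M$.

A *word* of length $m$ is a formal tensor $w=a_0\alpha_1a_1\cdots\alpha_ma_m$ with coefficients $a_i\in M$. Words span a \*-algebra $\mathcal W$ under concatenation, with $\alpha^*=\bar\alpha$. Define linear maps on $\mathcal W$ by
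$$\ell(w)=a_0\ell_{\alpha_1}a_1\cdots\ell_{\alpha_m}a_m,\qquad W(w)=\sum_{k=0}^m a_0\ell_{\alpha_1}\cdots\ell_{\alpha_k}a_k\,\ell^*_{\bar\alpha_{k+1}}\cdots\ell^*_{\bar\alpha_m}a_m .$$
We call $k$ the *splitting position*. Note that $W(w^*)=W(w)^*$, and that $W(w)\xi=\ell(w)\xi$ for $\xi\in H$.

Relation (3.1) gives Wick's product rule: $W(u)W(v)$ is $W(uv)$ plus the terms obtained by successive contractions $\alpha a\beta\mapsto\delta_{\bar\alpha\beta}E(a)$ at the junction of $u$ and $v$. Hence $W(\mathcal W)=\mathcal P$. For $x\in\mathcal W$, and for matrices over $\mathcal W$, we write $\|x\|=\|W(x)\|$ and $x\xi=W(x)\xi$.

We need a form of Haagerup's inequality [Ha]. If the words $w_j$ have length $m$, contractive coefficients and distinct letter sequences, then
$$\Big\|\sum\lambda_jw_j\Big\|\le(m+1)\Big(\sum|\lambda_j|^2\Big)^{1/2}.\tag{3.2}$$
Indeed, $\ell(u)$ and $\ell(v)$ have orthogonal ranges when $u,v$ have equal length and different letter sequences. Each splitting position therefore gives a block matrix with at most one term in each block. Its norm is at most the $\ell^2$ norm of the block norms.

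Let $G$ be the group of finitely supported permutations of the alphabet that commute with the involution. It is locally finite. It acts on $\mathcal P$ through unitaries that fix $H$ pointwise and commute with $M$.

**Proposition 2.** *There is a linear assignment of $(n+2)$-linear maps $\Lambda_\phi:\mathcal P^{n+2}\to X$ to cochains $\phi\in C^n$ with the following properties.*

1. *For finite families $u_a,v_b\in\mathcal P$ and $\eta_a,\xi_b\in H$,*
$$\Big|\sum_{a,b}\langle\Lambda_\phi(u_a^*,x_1,\dots,x_n,v_b)\xi_b,\eta_a\rangle\Big|\le\|\phi\|\prod_{j=1}^n\|x_j\|\,\Big\|\sum u_a\eta_a\Big\|\,\Big\|\sum v_b\xi_b\Big\|.\tag{3.3}$$
*Also $\|\Lambda_\phi\|_{cb}\le\|\phi\|_{cb}$.*
2. *$\Lambda_\phi$ is $G$-invariant, left $M$-linear in its first variable and right $M$-linear in its last.*
3. *$\Lambda_{d^j\phi}(x_0,\dots,x_{n+2})=\Lambda_\phi(x_0,\dots,x_jx_{j+1},\dots,x_{n+2})$.*
4. *The operator $\phi\mapsto\Lambda_\phi(1,\cdot,\dots,\cdot,1)$ is homotopic to the identity.*

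*Proof.* We first find nets $c_\alpha^{(\iota)}\in M$ of norm at most $2$, with $c_{\bar\alpha}^{(\iota)}=(c_\alpha^{(\iota)})^*$, such that
$$p(c^{(\iota)})\to\Phi(p(c))\quad\text{weak*}\tag{3.4}$$
for every polynomial $p$ with coefficients in $M$. Since $E$ is normal and faithful, and $p$ may be replaced by $ap$, it suffices to arrange $\|E(p(c'))-E\Phi(p(c))\|<\varepsilon$ for finitely many $p$ at once.

For a character $\chi$ of the center, $M/\{a:\chi E(a^*a)=0\}$ is a $\mathrm{II}_1$ factor [Ta, Theorem V.5.2]. Popa's theorem [Po] says that its tracial ultrapower contains a diffuse abelian subalgebra free from any given separable subalgebra. Iterating gives a circular family free from the coefficients of our polynomials. Its mixed moments are $\chi E\Phi(p(c))$, since both are the same sum over noncrossing pairings.

Choose a suitable coordinate of this family and lift it to $M$. The required inequalities hold at $\chi$, hence on a clopen neighborhood of $\chi$. Compactness lets us patch along finitely many central projections. This proves (3.4).

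Let $B$ be the C\*-algebra of bounded nets generated by $M$ and these nets. By (3.4), the minimal Stinespring representation of $\lim_\iota:B\to B(H)$ is a representation $\rho$ on $\mathcal F$ sending $(c^{(\iota)}_\alpha)$ to $c_\alpha$. On $B^{n+2}$ define
$$\Lambda^0_\phi(x_0,\dots,x_{n+1})=\lim_\iota x_0^{(\iota)}\phi(x_1^{(\iota)},\dots,x_n^{(\iota)})x_{n+1}^{(\iota)}.$$
It satisfies property 3. By Cauchy–Schwarz it satisfies property 1 with the outer variables acting through $\rho$. In particular, it vanishes if an outer variable lies in $\ker\rho$.

Let $(e_\lambda)$ be an approximate unit of $\ker\rho$, put $f_\lambda=1-e_\lambda$, and set
$$\Lambda^1_\phi(x_0,\dots,x_{n+1})=\lim_{\lambda_1}\cdots\lim_{\lambda_n}\Lambda^0_\phi(x_0,x_1f_{\lambda_1},\dots,x_nf_{\lambda_n},x_{n+1}).$$
Since $\|xf_\lambda\|\to\|\rho(x)\|$ at every matrix level, $\Lambda^1_\phi$ descends to $\rho(B)$ and has property 1. It retains property 3, because a factor $f_{\lambda_j}$ can be deleted from an outer variable, and also from a product $x_jf_{\lambda_j}x_{j+1}f_{\lambda_{j+1}}$ in the limit over $\lambda_{j+1}$.

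Define $T_i\phi$ by the same formula with $x_0=x_{n+1}=1$, inserting $f_{\lambda_j}$ only for $j\ge i$. The same deletions give (2.1), so Lemma 1 gives property 4. Finally, average $\Lambda^1_\phi$ with an invariant mean on $G$. This preserves the other properties. ∎

We now fix $\phi$ and write $\Lambda(x_0,\dots,x_{n+1})=\Lambda_\phi(W(x_0),\dots,W(x_{n+1}))$ for $x_j\in\mathcal W$. We will use the following rule.

**(P)** *If a pair $\{\gamma,\bar\gamma\}$ is used in exactly one of the words $w_j$, then $\Lambda(w_0,\dots,w_{n+1})=0$.*

Indeed, by $G$-invariance we may average that word over $q$ fresh choices of $\gamma$. By (3.2), the average has norm $O(q^{-1/2})$.

## 4. Diagrams

A *symbol* is a finite tuple $\sigma=(b_k)$ in $M$ with $\sum E(b_k^*b_k)=1$. Then $\sigma^*=(b_k^*)$ is also a symbol. A unitary is a symbol with one entry.

A *string of length* $m\ge1$ is a sequence of symbols $\omega=(\sigma_1,\dots,\sigma_{m-1})$. Its adjoint is $(\sigma_{m-1}^*,\dots,\sigma_1^*)$. Choose $m$ fresh letters and an entry $b_l$ of each $\sigma_l$. This gives a word
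$$w_\kappa=\gamma_1b_1\gamma_2\cdots b_{m-1}\gamma_m,$$
where $\kappa$ records the chosen entries. By (3.1),
$$\sum_\kappa\ell(w_\kappa)^*a\,\ell(w_\kappa)=E(a)=\sum_\kappa\ell(w_\kappa^*)^*a\,\ell(w_\kappa^*).\tag{4.1}$$
A *law* is a countably supported probability measure on strings.

A *diagram* $\Delta$ has $n+2$ rows, numbered $0,\dots,n+1$. Each row has the form $a_0\square a_1\cdots\square a_m$ with $a_i\in M$ and $m\ge0$. The boxes are matched in ordered pairs, called *edges*, and each edge joins two different rows.

Given a string for each edge, put $w_\kappa$ in the first box of the edge and $w_\kappa^*$ in the second, using fresh letters for each edge. Apply $\Lambda$ and sum over the indices $\kappa$ of all edges. By $G$-invariance, the result does not depend on the choice of letters. If the strings are independent with laws $\nu=(\nu_e)$, denote its expectation by $V(\Delta,\nu)$. Reversing an edge amounts to replacing its law by the adjoint law.

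Now assign a law $\nu_\alpha$ to each letter, with $\nu_{\bar\alpha}=\nu_\alpha^*$. Define a multilinear map on $\mathcal W^{n+2}$ by
$$\Lambda^\nu(w_0,\dots,w_{n+1})=\sum_\pi V(\pi,\nu).\tag{4.2}$$
The sum is over all matchings that pair each occurrence of a letter $\alpha$ with an occurrence of $\bar\alpha$ in a different word. Such a matching is a diagram, and an edge from $\alpha$ to $\bar\alpha$ receives the law $\nu_\alpha$.

**Lemma 3.** *The map $\Lambda^\nu$ satisfies both estimates in Proposition 2(1). Moreover, $\|V(\Delta,\nu)\|\le C_\Delta\|\phi\|$, with $C_\Delta$ independent of $\nu$.*

*Proof.* Suppose first that the laws are finitely supported. For one letter $\alpha$ from each pair, put
$$\theta(\alpha)=q^{-1/2}\sum_{t=1}^q\sum_{\omega,\kappa}\nu_\alpha(\omega)^{1/2}\,\zeta_{\alpha t\omega\kappa}\,w_{\alpha t\omega\kappa}.$$
Here $w_{\alpha t\omega\kappa}$ is the word $w_\kappa$ of $\omega$, written with its own fresh letters, and the $\zeta$'s are independent uniform phases. Extend $\theta$ to a \*-endomorphism of $\mathcal W$ fixing $M$.

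By (4.1), the operators $L_\alpha=\ell(\theta(\alpha))$ satisfy (3.1). Thus $\theta$ preserves the vector norms in (3.3), and $\ell_\alpha\mapsto L_\alpha$ defines a \*-homomorphism.

In $W(\theta(x))$, the splitting positions at the original coefficients of $x$ give the image of $W(x)$ under this homomorphism. Every other position lies inside some $\theta(\alpha)$. There the $q$ summands have orthogonal ranges and orthogonal initial spaces, so they contribute $O(q^{-1/2})$. Hence, at each matrix level and uniformly in the phases,
$$\|\theta(x)\|\le\|x\|+O(q^{-1/2}).$$

It remains to show that $\mathbb E\Lambda(\theta w_0,\dots,\theta w_{n+1})\to\Lambda^\nu(w_0,\dots,w_{n+1})$. A term survives the expectation only if each phase occurs as often as its conjugate. So the total length is even, say $2h$. Terms with fewer than $h$ distinct phases contribute $O(1/q)$ in total. The other terms correspond to matchings, each with $q^h(1+O(1/q))$ choices of the indices $t$. A matching with an edge inside one word contributes zero by (P). The remaining matchings give (4.2).

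Giving each edge of $\Delta$ its own letter now bounds $V(\Delta,\nu)$ uniformly over all strings. General laws follow by approximation. ∎

In particular, $V(\Delta,\nu)$ is Lipschitz in each law for the total variation norm.

## 5. Long random strings and the operator $P$

Fix a finite set $\mathcal S$ of symbols that contains $1$ and is closed under adjoints. Let $\mu_L$ be the law of a string whose length is geometric on $\{1,2,\dots\}$ with mean $L$, and whose symbols are independent and uniform in $\mathcal S$. Then $\mu_L^*=\mu_L$.

Write $\nu\sigma\nu'$ for the law of the concatenation $(\omega,\sigma,\omega')$ of independent strings. Write $\nu\cdot\nu'$ for its average over $\sigma\in\mathcal S$.

Two edges are *parallel* if they join consecutive boxes $p,p+1$ of one row to consecutive boxes $q+1,q$, respectively, of another. Suppose the coefficients between them form the tensor $\sum b_k\otimes b_k^*$ for a symbol $\sigma=(b_k)$. By the definition of $V$, the two edges can then be *merged* into one edge with law $\nu\sigma\nu'$.

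**Lemma 4.** *Let $\sigma\in\mathcal S$.*

*(a) As $\min(L,L')\to\infty$, we have $\|\mu_L\sigma\mu_{L'}-\mu_L\cdot\mu_{L'}\|\to0$. Moreover $\mathbb E(\sum_kp_k^2)^{1/2}\to0$, where $p_k$ is the conditional probability that the inserted $\sigma$ is in position $k$, given the concatenated string.*

*(b) For fixed $L$ and $l$, we have $\|\mu_L^{\cdot l}\cdot\mu_R-\mu_R\|\to0$ as $R\to\infty$.*

*(c) If $t$ is geometric with mean $T\le L$, then $\mathbb E\,\mu_{L/T}^{\cdot t}=\mu_L$.*

*Proof.* Given only the total length $m$, the insertion position has law $\rho_k\propto\lambda^k$ on $1\le k<m$, where $\lambda=(1-1/L)/(1-1/L')$. Since $\lambda\to1$ and $m\to\infty$ in probability, $\max\rho_k\to0$ in probability.

The density of $\mu_L\sigma\mu_{L'}$ with respect to $\mu_L\cdot\mu_{L'}$ is $Z=|\mathcal S|\sum_k\rho_k1_{\{\sigma_k=\sigma\}}$. Given $m$, it has mean $1$ and variance at most $|\mathcal S|\max\rho_k$. Thus $Z\to1$ in $L^2$. Since also $p_k\le|\mathcal S|\rho_k/Z$, part (a) follows.

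Part (b) is the asymptotic shift invariance of the geometric law. Part (c) holds because a geometric sum of independent geometric variables is geometric. ∎

Given $\Delta$, add for each $i=0,\dots,n$ an edge from a new box at the right end of row $i$ to a new box at the left end of row $i+1$. Call this edge *leg $i$*, and give it the law $\mu_{R_i}$. Let $V^\sharp(\Delta,\nu)$ be the limit $\lim_{R_0}\cdots\lim_{R_n}$ of the value of the enlarged diagram. Define $\Lambda^{\sharp\nu}$ by (4.2) with $V^\sharp$ in place of $V$.

For the diagram without boxes, put
$$P_{\mathcal S}\phi(a_1,\dots,a_n)=V^\sharp(1,a_1,\dots,a_n,1),\qquad P\phi=\lim_{\mathcal S}P_{\mathcal S}\phi,$$
where the sets $\mathcal S$ are directed by inclusion.

**Lemma 5.** *The operator $P$ is homotopic to the identity.*

*Proof.* Define $T_i$ like $P$, adding only legs $i,\dots,n$. For fresh letters, $W(\bar\beta x\beta')=c_\beta^*W(x)c_{\beta'}$. So by Lemma 3, $T_i$ increases norms and cb norms by a factor of at most $4^{n+1}$.

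By Proposition 2(3), replacing $\phi$ by $d^j\phi$ multiplies rows $j$ and $j+1$. If $j<i$, this is concatenation. If $j\ge i$, it produces $\sum_\kappa W(uw_\kappa)W(w_\kappa^*v)$, where $w_\kappa$ belongs to leg $j$. In Wick's product rule, every term retaining a letter of this leg vanishes by (P). The complete contractions sum to $W(uv)$ by (4.1), so leg $j$ is simply deleted.

This proves (2.1). Apply Lemma 1 and Proposition 2(4). ∎

Assume from now on that $\|\phi\|\le1$. For $x\in M_D(\mathcal W)$ put
$$\|x\|_2^2=\Big\|\sum_{a,b}E\Phi\big(W(x_{ab})^*W(x_{ab})\big)\Big\|.$$

**Lemma 6.** *For $x_j\in\mathcal W$,*
$$\|\Lambda^{\sharp\nu}(x_0,\dots,x_{n+1})\|\le4^{n+1}\prod_j\|x_j\|.\tag{5.1}$$
*For $x_j\in M_D(\mathcal W)$ and $\xi,\eta\in H^D$,*
$$|\langle\Lambda_D^{\sharp\nu}(x_0,\dots,x_{n+1})\xi,\eta\rangle|\le\|x_0^*\eta\|\,\|x_{n+1}\xi\|\prod_{j=1}^n\big(\|x_j\|+\|x_j\|_2+\|x_j^*\|_2\big).\tag{5.2}$$

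*Proof.* For (5.1), represent each leg by a fresh letter and apply Lemma 3.

For (5.2), take fresh letters $\beta_{i,a}$, $1\le a\le D$, of law $\mu_{R_i}$. Apply (3.3) for $\Lambda^\nu$ to
$$u_a^*=\sum_b(x_0)_{ab}\beta_{0,b},\qquad y_j=\sum_{a,b}\bar\beta_{j-1,a}(x_j)_{ab}\beta_{j,b},\qquad v_b=\sum_a\bar\beta_{n,a}(x_{n+1})_{ab}.$$
Matching the fresh letters creates the legs and performs the matrix multiplication. The two vector norms in (3.3) are $\|x_0^*\eta\|$ and $\|x_{n+1}\xi\|$.

In $W(y_j)$, expand the two outer factors into creation and annihilation operators. Use $\ell_\beta^*p\,\ell_{\beta'}=\delta_{\beta\beta'}E\Phi(p)$, which holds for $p\in\mathcal P$ involving only other pairs of letters. The four resulting terms have norms at most $\|x_j\|$, $\|x_j\|_2$, $\|x_j^*\|_2$ and $0$. ∎

## 6. Only diagrams of bounded complexity survive

A *ribbon* is a maximal chain of successively parallel edges, possibly a single edge. A diagram is *broken* if two consecutive boxes of one row are matched into a common row by edges that are not parallel.

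In this section, all coefficients of diagrams are unitaries belonging to $\mathcal S$.

**Lemma 7.** *If $\Delta$ is broken and its edges have laws $\mu_{L_e}$, then $\|V^\sharp(\Delta)\|\to0$ as $\min_eL_e\to\infty$.*

*Proof.* Let the two offending edges go from consecutive boxes $\square\,a\,\square$ of row $i$ to row $j$. Condition on the concatenation $\omega$ of their strings through the symbol $a$. The cut position $k$ then has the law $(p_k)$ of Lemma 4(a).

Each possible cut factors the words of $\omega$ as $w_\kappa=w'aw''$. Row $i$ contains $w_\kappa$ and does not depend on $k$. Row $j$ contains $w'^*$ and $w''^*$, and its letter sequence determines $k$. Indeed, if $w'^*$ comes first, its first letter is $\bar\gamma_k$. If $w''^*$ comes first, then another box lies between the two, and its position determines $k$.

Represent every other edge by a fresh letter carrying its law. For each $\kappa$ and each $t\le q$, make a copy of $w_\kappa$ in fresh letters, which we call the new letters. Give them the law concentrated on the string of length one. Denote the resulting rows $i$ and $j$ by $x_{t\kappa}$ and $y_{t\kappa k}$, and put
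$$x=q^{-1/2}\sum_{t,\kappa}x_{t\kappa},\qquad y=q^{-1/2}\sum_{t,\kappa,k}p_k\,y_{t\kappa k}.$$
Different copies cannot be matched with each other. Hence $\Lambda^{\sharp\nu}$, evaluated at $x$, $y$ and the other rows, is exactly the conditional value of $\Delta$.

Consider the splitting positions in $W(x)$ and $W(y)$. A position with new letters on both sides contributes $O_\omega(q^{-1/2})$, since different $t$ give orthogonal ranges and orthogonal initial spaces. There are at most $C_\Delta$ other positions. By (4.1) and the orthogonality of distinct letter sequences, each contributes at most $1$ to $\|x\|$ and at most $(\sum p_k^2)^{1/2}$ to $\|y\|$.

Apply (5.1), let $q\to\infty$, and average over $\omega$. This gives
$$\|V^\sharp(\Delta)\|\le C_\Delta\,\mathbb E\Big(\sum_kp_k^2\Big)^{1/2},$$
which tends to zero by Lemma 4(a). ∎

**Lemma 8.** *If two rows of $\Delta$ are joined by at least $2n+6$ ribbons, and all edges have law $\mu_L$, then $\|V^\sharp(\Delta)\|\to0$ as $L\to\infty$.*

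*Proof.* By Lemma 7 we may assume that $\Delta$ is unbroken. Let the two rows be $i$ and $j$. Write row $i$ as $a_0\square a_1\cdots\square a_r$, and number its edges $1,\dots,r$. Let $J$ consist of one edge from each of $2n+6$ ribbons to row $j$. We will vary the lengths of the edges in $J$ in a way that changes only row $j$.

Fix integers $T$ and $Q$. For a vector $t$ of $r$ positive integers, let $v_L(t)$ be the value $V^\sharp(\Delta)$ with the law of each edge $e\le r$ changed to $\mu_{L/T}^{\cdot t_e}$. By Lemmas 3 and 4(c),
$$\|v_L(t)\|\le C_\Delta,\qquad V^\sharp(\Delta)=\mathbb E\,v_L(t),$$
where the $t_e$ are independent geometric variables of mean $T$.

Put $s_0=0$ and $s_e=t_1+\dots+t_e$. Call $t$ *good* if $s_0,\dots,s_{r-1}$ are distinct modulo $Q$. Let $\mathcal C(t)$ be the finite class of vectors that are congruent to $t$ modulo $Q$, agree with $t$ outside $J$, and have the same sum $s_r$. Both goodness and the probability of $t$ are constant on each class.

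Fix a good class $\mathcal C$. Take fresh letters $\gamma_1,\dots,\gamma_Q$ of law $\mu_{L/T}$, and extend their indices periodically. Put $b_l=a_e$ if $l\equiv s_e\pmod Q$ for some $1\le e<r$, and $b_l=1$ otherwise. The word
$$x_i=a_0\,\gamma_1b_1\gamma_2\cdots b_{s_r-1}\gamma_{s_r}\,a_r$$
depends only on $\mathcal C$. For every $t\in\mathcal C$ it factors as $a_0z_1a_1\cdots z_ra_r$, where $z_e$ runs from letter $s_{e-1}+1$ to letter $s_e$.

Put $z_e^*$ in the other box of edge $e$. Represent the edges that avoid row $i$ by fresh letters of law $\mu_L$. Only the word $x_j(t)$ in row $j$ depends on $t\in\mathcal C$.

The words $x_j(t)$ have equal lengths and distinct letter sequences. Indeed, since $\Delta$ is unbroken, their maximal runs of $\bar\gamma$'s correspond to the ribbons to row $i$, and the lengths of these runs determine $t$.

Now expand $\Lambda^{\sharp\nu}$ on these words. All the $\bar\gamma$'s must be matched into row $i$. An unbroken matching therefore sends each $z_e^*$, in reverse order, to an interval of row $i$ starting at a position congruent to $s_{e-1}+1$. These intervals partition the row. By goodness, the first must belong to $z_1$, the second to $z_2$, and so on.

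Thus every matching except the intended one is broken, and contributes $o(1)$ by Lemma 7. The intended matching contributes $v_L(t)+o(1)$, by merging and Lemma 4(a).

Sum over $t\in\mathcal C$ in the variable $x_j$. All $n+2$ words have length at most $s_r+C_\Delta$, so (3.2) and (5.1) give
$$\limsup_{L\to\infty}\Big\|\sum_{t\in\mathcal C}v_L(t)\Big\|\le C_\Delta\,s_r^{\,n+2}\,|\mathcal C|^{1/2}.$$
Summing over the classes, with dominated convergence, we obtain
$$\limsup_{L\to\infty}\|V^\sharp(\Delta)\|\le C_\Delta\Big(\mathbb P(t\text{ is not good})+\mathbb E\min\big\{1,\ s_r^{\,n+2}|\mathcal C(t)|^{-1/2}\big\}\Big),$$
with $C_\Delta$ independent of $T$ and $Q$.

By increasing all but one of the coordinates in $J$ and decreasing the remaining one, we see that
$$|\mathcal C(t)|\ge\big\lfloor\min_et_e/(|J|Q)\big\rfloor^{2n+5}.$$
As $T\to\infty$, the vector $t/T$ converges in law to independent exponential variables. Since $(2n+5)/2>n+2$, the expectation above tends to zero. The residues of the $t_e$ become independent and uniform, so the probability term has limit at most $r^2/Q$. Finally let $Q\to\infty$. ∎

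## 7. Proof of Theorem C

Put $r=n+1$ and $d_n=(2n+5)\binom{n+2}{2}$. By Lemma 8, diagrams with more than $d_n$ ribbons are negligible as $L\to\infty$. Fix $N$, unitaries $u_0,\dots,u_n\in M_N(M)$, and an odd integer $K\ge(d_n+1)N$.

### Step 1. A polynomial with small $L^2$ norm and large Hankel norm

Let $U_m(2\cos\theta)=\sin((m+1)\theta)/\sin\theta$, and put
$$f=\sum_mf_mU_m=\frac1K\sum_{j=0}^{K-1}(-1)^jU_{2j}.$$
Telescoping gives $f(2\cos\theta)=\sin(2K\theta)/(K\sin2\theta)$. Hence $|f|\le1$ on $[-2,2]$, while $\sum f_m^2=1/K$.

Consider the real symmetric matrix $\Gamma=(f_{l+l'})_{1\le l,l'\le2K}$. Test it on the vector with entry $(-1)^a$ at position $2a$ for $1\le a\le(K-1)/2$, and zeros elsewhere. The Rayleigh quotient is $(K-1)/(2K)$. So $\Gamma$ has a real unit eigenvector $(v_l)$ with eigenvalue $\lambda\ge1/3$.

### Step 2. The test matrices

For $1\le k\le d_n+1$, put $D=kN$ and $\hat u_j=u_j\oplus1_{D-N}$. Define $D\times rD$ coisometries
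$$Y=r^{-1/2}(\hat u_0,\dots,\hat u_n),\qquad Y'=(0,\dots,0,\hat u_n).$$
Take fresh letters $\alpha_{ab}$, $1\le a,b\le rD$, all of law $\mu_L$. Set
$$S_{ab}=(2D)^{-1/2}(\alpha_{ab}+\bar\alpha_{ba}),\qquad \Sigma=YSY^*,\qquad \Sigma'=YSY'^*.$$

By (3.1), $\ell(S)^*A\,\ell(S)=D^{-1}E(\operatorname{Tr}A)1$ for $A\in M_{rD}(M)$. Since $E(\operatorname{Tr}Y^*Y)=D$, both $\mathbf L=\ell(\Sigma)$ and $\ell(\Sigma')$ are isometries. As $\Sigma=\Sigma^*$, the Chebyshev recursion gives
$$W(\Sigma^m)=\sum_{l=0}^m\mathbf L^l(\mathbf L^*)^{m-l}=U_m(\mathbf L+\mathbf L^*).$$

Take
$$x_0=\sum_{l\ge1}v_l\Sigma^l,\qquad x_1=\dots=x_n=\sum_mf_m\Sigma^m,\qquad x_{n+1}=\sum_{l\ge1}v_l\Sigma^{l-1}\Sigma'.$$
Words of different lengths map $H$ to orthogonal subspaces. Thus $\|x_0^*\eta\|=\|\eta\|$ and $\|x_{n+1}\xi\|=\|\xi\|$. For $1\le j\le n$, the matrix $x_j$ is self-adjoint, with $\|x_j\|\le1$ and $\|x_j\|_2^2=D/K\le1$.

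Let $I_L(k)$ be the upper left $N\times N$ corner of $\Lambda_D^{\sharp\nu}(x_0,\dots,x_{n+1})$. By (5.2),
$$\|I_L(k)\|\le3^n\qquad(1\le k\le d_n+1).\tag{7.1}$$

### Step 3. A genus expansion of bounded degree

Expand $I_L(k)$ over the lengths $m_0,\dots,m_{n+1}$ of the rows, with weights $v_{m_0}f_{m_1}\cdots f_{m_n}v_{m_{n+1}}$, and over the matchings $\pi$ of the $2h=\sum m_j$ boxes. This is a finite sum whose index set does not depend on $k$ or $L$.

We take $\mathcal S$ large enough to contain the symbols $(D^{-1/2}(Y^*Y)_{ab})_{a,b}$ for all our values of $k$, together with unitaries spanning all the coefficients that occur. By Lemma 8 and multilinearity, we may discard the matchings with more than $d_n$ ribbons, at a cost $o(1)$ as $L\to\infty$.

Number the boxes $1,\dots,2h$ in reading order. Let gap $g$ be the space after box $g$, and let gap $0$ precede the first box. Gap $0$ carries $Y$, and gap $2h$ carries $Y'^*$. Every other gap carries $Y^*$ followed by $Y$, possibly in different rows.

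An edge joining $S_{ab}$ to $S_{a'b'}$ gives the factor $D^{-1}\delta_{ab'}\delta_{ba'}$. The matrix indices therefore link gap $g$ to gap $\pi(g+1)$. The gaps form one path from $0$ to $2h$, the *open face*, and $c$ cycles, the *closed faces*. We use the standard fact that $c\le h$, with equality exactly when $\pi$ is noncrossing [NS, Lecture 22]. After summation over the matrix indices, the coefficients form a tensor product with one factor for each face.

The matrix $Y$ is a direct sum of $k$ blocks. The first is $r^{-1/2}(u_0,\dots,u_n)$, and the others are the scalar coisometry $r^{-1/2}(1,\dots,1)$. The block index is constant along each face. The open face lies in the first block, so its tensor does not depend on $k$.

A closed face contributes $A+(k-1)N\mathbf 1$. Here $A$ comes from the first block and does not depend on $k$, while $\mathbf 1$ is the tensor with all coefficients equal to $1$. Assign one factor $D^{-1}$ to each closed face, and put $z=1/k$. Each closed face then contributes
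$$zA/N+(1-z)\mathbf 1,\tag{7.2}$$
and a scalar factor $(z/N)^{h-c}$ remains.

Suppose $\pi$ has $b\le d_n$ ribbons. Exactly $h-b$ closed faces lie between two parallel edges. Each of them carries the tensor $D^{-1}\sum_{a,a'}(Y^*Y)_{aa'}\otimes\big((Y^*Y)_{aa'}\big)^*$, which comes from a symbol in $\mathcal S$. By merging and Lemma 4(a), we may replace each such symbol by $1$, at a cost $o(1)$. The term for $\pi$ then becomes a polynomial in $z$ of degree at most
$$(h-c)+\big(c-(h-b)\big)=b\le d_n.$$

We have found an $M_N(X)$-valued polynomial $\Psi_L$ of degree at most $d_n$ with $I_L(k)=\Psi_L(1/k)+o(1)$. Lagrange interpolation at $1,\frac12,\dots,\frac1{d_n+1}$, together with (7.1), gives
$$\limsup_{L\to\infty}\|\Psi_L(0)\|\le B_n,\tag{7.3}$$
where $B_n$ depends only on $n$.

### Step 4. The planar part

A noncrossing matching has at most one ribbon between any two rows, so none was discarded. Thus $\Psi_L(0)$ is the sum over all noncrossing matchings, with every coefficient on a closed face replaced by $1$.

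Call an outermost edge of such a matching an *arch*. The open face consists of the gaps outside all arches, and the $u_j$ now occur only there. Write $u\odot u^*$ for the matrix with entries $\sum_eu_{ae}\otimes(u^*)_{eb}$. The coefficients flanking the last arch form the tensor $r^{-1/2}u_n\odot u_n^*$. Those flanking any other arch form $r^{-1}\sum_ju_j\odot u_j^*$.

Each arch spans at least one of the $n+1$ breaks between rows. There are therefore at most $n+1$ arches. If there are exactly $n+1$, the matching consists of ribbons of widths $l_0,\dots,l_n\ge1$, where ribbon $i$ joins the end of row $i$ to the beginning of row $i+1$. Call such a matching a *star*. The weights of the stars sum to
$$\sum_{l_0,\dots,l_n} v_{l_0}f_{l_0+l_1}\cdots f_{l_{n-1}+l_n}v_{l_n}=\lambda^n.$$

In a star, ribbon $i$ merges with leg $i$ into a single edge of law $\mu_L1\mu_L1\cdots1\mu_{R_i}$. By Lemma 4(a) and (b), this law can be replaced by $\mu_{R_i}$, with an error tending to zero as $R_i\to\infty$ and then $L\to\infty$.

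Put $F=F_{P_{\mathcal S}\phi}$ and $\mathbf m=r^{-1}\sum_j[u_j]$. By the definition of $P_{\mathcal S}$, the stars together contribute
$$\lambda^nr^{-1/2}F(\mathbf m,\dots,\mathbf m,[u_n])+o(1).\tag{7.4}$$

Now choose two unitaries $u_j^+,u_j^-$ for each $j<n$, and keep $u_n$ fixed. Sum $\Psi_L(0)$ over the $2^n$ choices, weighted by the product of the signs.

For a matching that is not a star, expand the sums over $j$ at its arches. There are at most $n-1$ arches before the last one. Each resulting term is therefore independent of some $u_j$ with $j<n$, and cancels in the signed sum. In (7.4), only the terms that use every $j<n$ exactly once survive.

Put $\mathbf d_j=[u_j^+]-[u_j^-]$. Letting $L\to\infty$ and using (7.3), we get
$$\Big\|\sum_\vartheta F\big(\mathbf d_{\vartheta(0)},\dots,\mathbf d_{\vartheta(n-1)},[u_n]\big)\Big\|\le C_n:=6^nr^{n+1/2}B_n,\tag{7.5}$$
where $\vartheta$ runs over the permutations of $\{0,\dots,n-1\}$. For fixed unitaries this holds for all sufficiently large $\mathcal S$. Hence it also holds with $F=F_{P\phi}$, for every $N$ and all choices of unitaries.

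### Step 5. Removing the symmetrization

Let $g_0,\dots,g_n\in M_{N'}(M)$ be unitaries. In $\mathbb C^{n+1}$, with basis $e_0,\dots,e_n$, let $p_j^\pm$ be the projection onto $\mathbb C(e_j\pm e_{j+1})$. Then $\tau_j:=p_j^+-p_j^-=e_{j,j+1}+e_{j+1,j}$. Apply (7.5) with
$$u_j^\pm=p_j^\pm\otimes g_j+(1-p_j^\pm)\otimes g_{j+1},\qquad u_n=1\otimes g_n.$$

The function $F_{P\phi}$ depends on each argument $u$ linearly through $u\odot u^*$. For $\mathbf d_j$, this tensor equals $\tau_j\otimes(g_j\odot g_j^*-g_{j+1}\odot g_{j+1}^*)$. The $(0,n)$ entry of $\tau_{\vartheta(0)}\cdots\tau_{\vartheta(n-1)}$ is $1$ for the identity permutation and $0$ for every other permutation. So the $(0,n)$ entry of the sum in (7.5) is
$$F_{P\phi}\big([g_0]-[g_1],\dots,[g_{n-1}]-[g_n],[g_n]\big).$$
By (2.2), this equals $F_{\mathcal NP\phi}(g_0,\dots,g_n)$.

Thus $\|(\mathcal NP\phi)_{N'}(a_1,\dots,a_n)\|\le C_n$ for every $N'$ and all unitaries $a_j\in M_{N'}(M)$. The Russo–Dye theorem extends this bound to the unit ball, so $\|\mathcal NP\phi\|_{cb}\le C_n$. Together with Lemma 5, this proves Theorem C, and hence Theorems A and B. ∎
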